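\documentclass[a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\tN}{\widetilde N}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\br}[1]{\langle #1\rangle}
\begin{document}
\title{Natural operations on the fundamental class and embeddings of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is the least dimension of a Euclidean space into which all closed $n$-manifolds embed. Manifolds, immersions and embeddings are smooth, and $\alpha(n)$ is the number of ones in the binary expansion of $n$. Whitney [1] embedded every closed $n$-manifold into $\R^{2n}$. For immersions the optimal dimension was found by R.~Cohen, who completed the work of Massey [2] and of Brown and Peterson [3]:

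\smallskip
\noindent{\bf Theorem 1.} [4] {\it For $n>1$ every closed $n$-manifold immerses into $\R^{2n-\alpha(n)}$.}
\smallskip

We consider the same problem for embeddings. Let $E(n)$ be the least $m$ such that every closed $n$-manifold embeds into $\R^m$. The product of the spaces $\R P^{2^i}$ over the binary digits $2^i$ of $n$ has $\bar w_{n-\alpha(n)}\ne0$, so $E(n)\ge 2n-\alpha(n)+1$. The {\it embedding conjecture} predicts equality; see the surveys [5], [6].

R.~Brown [7] proved the conjecture up to cobordism. For the manifolds themselves, $E(n)\le 2n-1$ if $n>4$ is not a power of two [2], [8], and embeddings into $\R^{2n-2}$ were studied in [9]. Each further dimension brings a new obstruction of higher order. As far as we know, it has not been shown that $2n-E(n)$ is unbounded. We obtain two thirds of the conjectured saving in almost all dimensions:

\smallskip
\noindent{\bf Theorem 2.} {\it Let $d\ge1$ and $R=\lfloor 3d/2\rfloor+4<n$. Assume that $\alpha(j)>R$ for every $j$ with $|j-n|\le R$. Then every closed $n$-manifold embeds into $\R^{2n-d}$. In particular, for all $n$ outside a set of density zero,
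$$2n-\alpha(n)+1\ \le\ E(n)\ \le\ 2n-\tfrac23\,\alpha(n)+O(\log\log n).$$}

Thus for almost all $n$ the difference $2n-E(n)$ has order exactly $\log n$. The proof does not use Theorem~1. The hypothesis fails for some $n$ with large $\alpha(n)$, such as $n=2^r-1$. A different argument gives a qualitative result in all dimensions:

\smallskip
\noindent{\bf Theorem 3.} {\it For each $d\ge 1$ there is $D$ such that, for all $n$, every closed $n$-manifold which immerses into $\R^{2n-D}$ embeds into $\R^{2n-d}$. Hence, by Theorem~1, $2n-E(n)$ tends to infinity along a sequence of dimensions if and only if $\alpha(n)$ does.}
\smallskip

The conjecture itself is not proved here: we lose the factor $2/3$, and in the exceptional dimensions we get no linear bound.

As in the work of Cencelj, Repov\v s and M.~Skopenkov on knotted tori [10], the problem is reduced to one obstruction to removing singularities, and the obstruction is controlled without being computed. Ours is the stable Euler class [12] attached to Haefliger's deleted product criterion [11]. The new point is that it is the value on the fundamental class of an operation which is natural both in the space and in a system of local coefficients. Adjoint functors then reduce the question to Eilenberg--MacLane spaces, in the spirit of Bousfield and Kan [13]. There we apply a weighted form of Pirashvili's vanishing lemma [14], [15]. For Theorem~3 we adapt the algebraic proofs of Lin's theorem in [16], [17].

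Let us fix the notation. We work in $\infty$-categories, so all limits and colimits are homotopy ones. For functors to pointed spaces, $\Nat$ is the space of pointed natural transformations. If $L$ is left adjoint to $U$, then
$$\Nat(F,G\circ L)\simeq\Nat(F\circ U,G),\eqno(1)$$
and the same holds for functors to spectra. A spectrum is {\it $l$-connective} if its homotopy vanishes below degree $l$, and {\it connective} if this holds for $l=0$. Let $H$ be the mod~2 Eilenberg--MacLane spectrum; homology has coefficients $\Z_2=\Z/2$ unless others are shown. Let $\dots\to S_1\to S_0=S^0_{(2)}$ be the minimal Adams tower. A homotopy class of a spectrum $P$ has {\it Adams filtration} $\ge f$ if, 2-locally, it comes from $S_f\wedge P$.

Let $\sigma$ be the sign representation of $\Z_2$. For a spectrum $P$ with an involution, denote by $P_h$ and $P^h$ its homotopy orbits and fixed points, and put $P\br k=(S^{k\sigma}\wedge P)_h$. The inclusion $S^0\subset S^\sigma$ induces a map $a:P\br k\to P\br{k+1}$. Write $NP=P\wedge P$, with the involution exchanging the factors.

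A {\it pair} $(B,\cL)$ is a connected pointed space $B$ with a local system $\cL$ of connective spectra. A morphism consists of a pointed map $\phi:B\to B'$ and a map $\cL\to\phi^*\cL'$. Denote this category by $\mathcal P$. (To keep $\mathcal P$ and the category $\mathcal V$ below small, we require their objects to have countable homotopy groups.) Let $Y=C(B;\cL)$ be the twisted homology spectrum, that is, the colimit of $\cL$ over $B$. Let $\tN$ be the cofibre of the equivariant diagonal map
$$C(B;\cL\wedge\cL)\to C(B\times B;\cL\boxtimes\cL)=NY.$$

Suppose that $B$ is a finite complex. Then $B\times B$ is obtained from its diagonal by attaching finitely many free cells. So $\tN$ is a finite extension of induced spectra, and the norm map $\tN\br k\to(S^{k\sigma}\wedge\tN)^h$ is an equivalence. For $z:S^n\to Y$ and $k\ge-n$ form the equivariant map
$$S^n\xrightarrow{\ z\wedge z\ }S^{-n\sigma}\wedge NY\longrightarrow S^{-n\sigma}\wedge\tN\xrightarrow{\ a^{n+k}\ }S^{k\sigma}\wedge\tN.$$
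Inverting the norm map, we get a pointed natural transformation
$$o_k:\ F(B,\cL):=\Omega^{\infty+n}Y\longrightarrow\Omega^{\infty+n}\tN\br k,\qquad a\,o_k=o_{k+1}.$$
For any pair, $F(B,\cL)$ is the filtered colimit of $F(B',\cL|_{B'})$ over finite connected pointed complexes $B'\to B$. Thus $F$ is left Kan extended from the pairs with finite base, and $o_k$ extends to all of $\mathcal P$.

From now on $M$ is a closed connected $n$-manifold; connectedness is no loss of generality. Its pair is $(M,S^{n-TM})$, and the fundamental class lies in $\pi_nY$. Put $o_k(M)=o_k([M])\in\pi_n\tN\br k$. The next lemma restates classical facts.

\smallskip
\noindent{\bf Lemma 4.} {\it {\rm(a)} If $2k\ge n+3$ and $o_k(M)=0$, then $M$ embeds into $\R^{n+k}$.

{\rm(b)} If $M$ immerses into $\R^{n+k}$, then $o_k(M)$ comes from $\pi_n(NY\br k)$.}
\smallskip

{\bf Proof.} Let $W\subset M\times M$ be the complement of a small open invariant tubular neighbourhood of the diagonal $\Delta$. After smashing with $S^{-n-n\sigma}$, Atiyah duality identifies $NY\to\tN$ with the Spanier--Whitehead dual of $W_+\to(M\times M)_+$, and $[M]\wedge[M]$ with the unit. Hence $o_k(M)$ is the stable cohomotopy Euler class of the bundle $W\times_{\Z_2}(n+k)\sigma$ over $W/\Z_2$.

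(a) The base has dimension $2n\le2(n+k)-3$. By the fibrewise Freudenthal theorem, the vanishing of the Euler class gives a nowhere zero section [12]. This is an equivariant map $M\times M-\Delta\to S^{n+k-1}$. Haefliger's theorem [11] states that if $2m\ge3(n+1)$ and there is an equivariant map $M\times M-\Delta\to S^{m-1}$, then $M$ embeds into $\R^m$.

(b) An immersion $g$ gives the section $g(x)-g(y)$, which has no zeros on $\partial W$. So the Euler class lifts to the pair $(W,\partial W)$. By duality the lift lies in $\pi_n$ of $C(W;\cL\boxtimes\cL)\br k$, and this spectrum maps to $\tN\br k$ through $NY\br k$. $\square$
\smallskip

Our main lemma shows that the obstruction has high Adams filtration:

\smallskip
\noindent{\bf Lemma 5.} {\it Let $e,f\ge1$ and $R=e+f-1<n$. Assume that $\alpha(j)>R$ whenever $|j-n|\le R$. Then $o_{n-e}(M)$ has Adams filtration at least $f$.}
\smallskip

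Such a class vanishes in one more dimension:

\smallskip
\noindent{\bf Lemma 6.} {\it Let $P$ be a $c$-connective spectrum with an involution and let $e\ge1$. If $x\in\pi_{c+e}(P_h)$ has Adams filtration at least $f$, where $2f\ge e+6$, then $ax=0$.}
\smallskip

{\bf Proof.} After inverting $2$, the class $x$ comes from $P$, and $a$ is null non-equivariantly. So we may work 2-locally. Let $A$ be the mod~2 Steenrod algebra. By Adams [18], $\mathrm{Ext}_A^{s,t}(\Z_2,\Z_2)=0$ for $0<t-s<2s-3$; for $t=s$ this group is generated by $h_0^s$. Hence $\tau_{\le e}S_{f-1}$ and $\tau_{\le e}S_f$ are both $H\Z_{(2)}$, and the map between them is multiplication by $2$. So $x$ comes from a class $2y\in H_{c+e}(P_h;\Z_{(2)})=\pi_{c+e}(S_{f-1}\wedge P_h)$. On integral homology, $a$ is the product with the Euler class of $\sigma$ in $H^1(\R P^\infty;\Z^{\rm tw})=\Z_2$. Thus $a(2y)=0$, and so $ax=0$. $\square$
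\smallskip

Let us deduce Theorem~2, assuming Lemma~5. Put $e=d+1$ and $f=\lfloor d/2\rfloor+4$, so that $R=e+f-1$ and $2f\ge e+6$. Apply Lemma~6 to the $(n-e)$-connective spectrum $S^{(n-e)\sigma}\wedge\tN$. We get $o_{n-d}(M)=a\,o_{n-e}(M)=0$. Since $n\ge2^{R+1}-1\ge2d+3$, Lemma~4(a) gives the embedding.

For the last assertion take $x/2<n\le x$ and $\lambda=\lceil\log_2\log_2x\rceil$. For all but a proportion $O(2^{-\lambda})$ of these $n$, the binary digits in positions $\lambda,\dots,2\lambda-1$ include both a zero and a one. Then adding or subtracting an integer at most $2^\lambda$ does not change the higher digits. So $\alpha(j)\ge\alpha(n)-2\lambda$ for $|j-n|\le2^\lambda$, and we may take $d=\lfloor\frac23(\alpha(n)-2\lambda-5)\rfloor$. (If this number is not positive, Whitney's theorem suffices.)

\smallskip
{\bf Proof} of Lemma~5 consists of three steps.

\smallskip
{\it Step 1. Resolution of the coefficients.} Put $k=n-e$. For any pair $(B,\cL)$ let $X$ be the Borel construction of $B\times B$, and let $X_0=B\times\R P^\infty$ be that of the diagonal. The equivariant local system $S^{k\sigma-k}\wedge\cL\boxtimes\cL$ defines a local system $\cM$ of connective spectra on $X$. We have $\Sigma^{-k}\tN\br k=C(X,X_0;\cM)$, so $o_k$ takes values in $\Omega^{\infty+e}C(X,X_0;\cM)$.

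For a local system $\mathcal K$ on $X$, let $T\mathcal K$ be the constant system with fibre $H\wedge C(X;\mathcal K)$. Let $\bar T\mathcal K$ be the fibre of the canonical map $\mathcal K\to T\mathcal K$. Every map from $\mathcal K$ to a constant system of $H$-modules factors through $T\mathcal K$, and hence is null on $\bar T\mathcal K$.

For the pair of the manifold $M$, the system $\cM$ is a stable spherical fibration of rank zero. The cofibre of $S_{i+1}\to S_i$ is an $H$-module. So by the Thom isomorphism the cofibre of $S_{i+1}\wedge\cM\to S_i\wedge\cM$ is a constant system of $H$-modules. By induction on $i$, the map $\bar T^i\cM\to S_0\wedge\cM$ lifts to $S_i\wedge\cM$. Let $\cM'$ be the cofibre of $\bar T^f\cM\to\cM$. It therefore suffices to show that $o_k(M)$ maps to zero in $\pi_eC(X,X_0;\cM')$.

Return to an arbitrary pair. The $f$-fold composite of $\mathrm{id}\to T$ is a cube of exact functors with total fibre $\bar T^f$. So $\cM'=\lim_I T^{|I|}\cM$, where $I$ runs over the nonempty subsets of $\{1,\dots,f\}$. For $Z=X$ or $X_0$ put
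$$G(Z)={\lim}_I\ \tau_{\le R}\,C(Z;T^{|I|}\cM),$$
and let $G$ be the cofibre of $G(X_0)\to G(X)$. A limit over $I$ lowers connectivity by at most $f-1$. So the fibre of the natural map $C(X,X_0;\cM')\to G$ is $(R+2-f)$-connective. As $R+2-f=e+1$, this map is injective on $\pi_e$.

It now suffices to prove that the space $\Nat(F,\Omega^{\infty+e}G)$, formed over $\mathcal P$, is contractible. Write $G$ as the fibre of $\Sigma G(X_0)\to\Sigma G(X)$. Then this space is a finite limit of the spaces
$$\Nat\bigl(F,\ \Omega^{\infty+e-1}\tau_{\le R}\,C(Z;T^q\cM)\bigr),\qquad q\ge1,\quad Z=X\text{ or }X_0.\eqno(2)$$
We show that each of them is contractible.

\smallskip
{\it Step 2. Reduction to Eilenberg--MacLane spaces.} Let $\mathcal V$ be the category of pairs $(V,V')$ of $H$-modules, where $V$ has homotopy only in degrees $1,\dots,R$ and $V'$ only in degrees $0,\dots,R$. The functor
$$L:\mathcal P\to\mathcal V,\qquad L(B,\cL)=\bigl(\tau_{\le R}(H\wedge B),\ \tau_{\le R}(H\wedge Y)\bigr),$$
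has the right adjoint $U(V,V')=(\Omega^\infty V,\ \text{the constant system }V')$. Indeed, a map from $\cL$ to a constant system $V'$ is the same as a map $Y\to V'$.

By the definition of $T$,
$$C(Z;T^q\cM)\simeq Z_+\wedge(H\wedge X_+)^{\wedge(q-1)}\wedge H\wedge C(X;\cM).$$
Write $\otimes$ for the tensor product over $H$, and put
$$c_X(V)=\bigl((H\oplus V)^{\otimes2}\bigr)_h,\qquad c_{X_0}(V)=(H\oplus V)\wedge\R P^\infty_+,$$
$$\Psi_0(V,V')=c_Z(V)\otimes\bigl(H\wedge c_X(V)\bigr)^{\otimes(q-1)}\otimes\bigl(S^{k\sigma-k}\wedge V'^{\otimes2}\bigr)_h.$$
Here $H\wedge c_X(V)$ is a module through its second factor. Since $c_Z(H\wedge B)=H\wedge Z_+$, the spectrum $C(Z;T^q\cM)$ is naturally $\Psi_0(H\wedge B,H\wedge Y)$. All the factors are connective, so its $R$-truncation depends only on the $R$-truncations of the arguments. Put $\Psi=\Sigma^{1-e}\tau_{\le R}\Psi_0$. By (1), the space (2) equals
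$$\Nat(F\circ U,\ \Omega^\infty\Psi),\eqno(3)$$
formed over $\mathcal V$.

For any functor $\Phi$ from $\mathcal V$ to spectra, $\Phi(V_1\oplus\dots\oplus V_p,V')$ splits naturally into cross effects indexed by the subsets of $\{1,\dots,p\}$. Each depends only on $V'$ and the $V_i$ with $i$ in the subset. Say that $\Phi$ has {\it weight at most $R$} if the cross effect of the full set vanishes whenever each $V_i$ is $l_i$-connective, $l_i\ge 1$, and $l_1+\dots+l_p>R$.

The full cross effect of $\Psi_0$ is a colimit of tensor products which contain every $V_i$, all other factors being connective. So it is $(l_1+\dots+l_p)$-connective. Cross effects are natural summands and thus commute with truncation. Hence $\Psi$ has weight at most $R$. Also, $\Psi$ has no homotopy above degree $R$.

\smallskip
{\it Step 3. Vanishing.} Let $\mathcal I$ be the class of functors $K$ from $\mathcal V$ to spectra with the following property: the spectrum of natural transformations $K\wedge K'\to\Phi$ is zero for every functor $K'$ and every $\Phi$ of weight at most $R$. This class is closed under colimits, shifts, extensions, retracts, and smash products with arbitrary functors. We need three facts.

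(i) {\it Let $1\le l_i\le R$ and $l_1+\dots+l_p>R$. Let $K(V,V')=K_0(\tau_{\ge l_1}V,\dots,\tau_{\ge l_p}V,V')$, where the functor $K_0$ vanishes as soon as one of its first $p$ arguments does. Then $K\in\mathcal I$.}

The functor $V\mapsto(V,\tau_{\ge l_1}V,\dots,\tau_{\ge l_p}V)$ is right adjoint to the direct sum of modules $V_0,\dots,V_p$, where $V_i$ is $l_i$-connective for $i\ge1$. By (1) we must consider natural transformations
$$K_0(V_1,\dots,V_p,V')\wedge K'(V_0,V')\to\Phi(V_0\oplus\dots\oplus V_p,V').$$
By the weight condition, the target is a sum of functors each independent of some $V_i$ with $i\ge1$. The zero module is terminal, so by (1) a transformation to such a functor can be computed by setting $V_i=0$. Then the source vanishes. This proves (i).

Call a functor $P$ from $\mathcal V$ to connective spectra {\it negligible} if $\Sigma^\infty\Omega^\infty P\in\mathcal I$.

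(ii) {\it If $P'\to P\to P''$ is a cofibre sequence of functors to connective spectra, and $P'$ and $P''$ are negligible, then so is $P$.}

Indeed, $\Omega^\infty P''$ is the bar construction for the action of $\Omega^\infty P'$ on $\Omega^\infty P$. So the cofibre of $\Sigma^\infty\Omega^\infty P\to\Sigma^\infty\Omega^\infty P''$ has an exhaustive filtration with quotients $\Sigma^i\Sigma^\infty(\Omega^\infty P)_+\wedge(\Omega^\infty P')^{\wedge i}$, $i\ge1$. These lie in $\mathcal I$, which proves (ii).

(iii) {\it For $j\geq 1$ the functor $V\mapsto H_j(\Omega^\infty V)$ has a finite filtration whose quotients are retracts of functors
$$\Gamma_1(\pi_{l_1}V)\otimes\dots\otimes\Gamma_p(\pi_{l_p}V),\qquad \Gamma_i(0)=0,\quad l_1+\dots+l_p\ge\alpha(j).$$}

The homotopy category of $H$-modules is that of graded vector spaces. Homology commutes with filtered colimits, so we may assume that $\pi_*V$ is finite. By Serre [19], $H^*(K(\Z_2,l))$ is the polynomial algebra on the primitive classes $Sq^I\iota$, with $I$ admissible of excess less than $l$. Its space of primitives $\Pi_l$ has as a basis the $Sq^I\iota$ of excess at most $l$. For $I=(i_1,i_2,\dots)$ put $r_s=i_s-2i_{s+1}$. The excess is $\sum r_s$, and the degree of $Sq^I\iota$ is $\sum r_s2^s+(l-\sum r_s)$. This is a sum of $l$ powers of two. So the part $\Pi_l^u$ of degree $u$ vanishes unless $\alpha(u)\le l$.

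Dually, filter the Pontryagin algebra $H_*(\Omega^\infty V)$ by powers of its augmentation ideal. The associated graded algebra is naturally the exterior algebra on
$$\bigoplus\nolimits_{l,u}Q_{l,u},\qquad Q_{l,u}=\pi_lV\otimes(\Pi_l^u)^*\quad\text{in degree }u.$$
So the quotients in degree $j$ are finite sums of tensor products of functors $\Lambda^b(Q_{l,u})$. If $b=2^{c_1}+\dots+2^{c_s}$ is the binary expansion, the corresponding multinomial coefficient is odd. Hence coproduct and product make $\Lambda^b$ a retract of $\Lambda^{2^{c_1}}\otimes\dots\otimes\Lambda^{2^{c_s}}$. A nonzero factor $\Lambda^{2^c}(Q_{l,u})$ lies in degree $2^cu$, and $\alpha(2^cu)\le l$. These degrees add up to $j$, and $\alpha$ is subadditive. This proves (iii).

Now consider the space (3). We have $FU(V,V')=\Omega^{\infty+n}\bigl((\Omega^\infty V)_+\wedge V'\bigr)$. Since $\Psi$ has no homotopy above degree $R$, we may replace $FU$ by $\Omega^\infty P$, where
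$$P=\tau_{\le R}\,\tau_{\ge0}\,\Sigma^{-n}\bigl((\Omega^\infty V)_+\wedge V'\bigr).$$
For $0\le t\le R$ the K\"unneth theorem gives
$$\pi_tP=\bigoplus\nolimits_{v=0}^RH_{n+t-v}(\Omega^\infty V)\otimes\pi_vV'.$$
By hypothesis $\alpha(n+t-v)>R$. Use the Postnikov tower of $P$ and (iii). They show that $P$ is a finite extension of retracts of Eilenberg--MacLane spectra on groups
$$\Gamma_1(\pi_{l_1}V)\otimes\dots\otimes\Gamma_p(\pi_{l_p}V)\otimes\pi_vV',\qquad l_1+\dots+l_p>R,$$
placed in degrees $t\ge0$. These are negligible by (i), so $P$ is negligible by (ii). Thus (3) is contractible. Lemma~5 and Theorem~2 are proved. $\square$
\smallskip

The rest of the paper proves Theorem~3. It rests on a version of Lin's theorem which is uniform in the spectrum:

\smallskip
\noindent{\bf Lemma 7.} {\it For each $d\ge1$ there are an integer $s$ and a power of two $q$ with the following property. If $Z$ is a finite $b$-connective spectrum and $3(b+1)\equiv1\pmod q$, then $a^s:NZ\br{-s}\to NZ\br0$ is zero on $\pi_{2b+d}$.}
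\smallskip

Assume this for the moment and put $D=s+2q+2d+3$. Suppose that $M$ immerses into $\R^{2n-D}$; then $n\ge D\ge 2d+3$. Choose $1\le t\le q$ with $3(n-d-t)\equiv1\pmod q$, and put $k=n-d-2t-2$. Since $k-s\ge n-D$, Lemma~4(b) lifts $o_{k-s}(M)$ to a class $x\in\pi_n(NY\br{k-s})$.

Let $K$ be the $t$-skeleton of a triangulation of $M$, let $Y'=C(K;\cL)$, and let $Y''=Y/Y'$. The spectrum $Z=\Sigma^kY''$ is $b$-connective for $b=n-d-t-1$. We have $NY''\br{k+i}=\Sigma^{-k}NZ\br i$ and $n+k=2b+d$. By Lemma~7, the class $a^sx$ maps to zero in $NY''\br k$.

The fibre of $NY\to NY''$ is an extension of $NY'$ and the induced spectrum $(\Z_2)_+\wedge Y'\wedge Y''$. The map $a$ is null on induced spectra. Hence $a^{s+1}x$ comes from $NY'\br{k+1}$, and $o_{k+1}(M)$ comes from $\tN_K\br{k+1}$, where $\tN_K$ is formed for the pair $(K,\cL|_K)$.

Take an embedding $g:K\to\R^{2t+1}$. Off the diagonal of $K\times K$, the nonzero vector $g(y)-g(y')$ gives an equivariant fibrewise null-homotopy of $S^0\subset S^{(2t+1)\sigma}$. By excision, $a^{2t+1}$ is null on $\tN_K$. Therefore $o_{n-d}(M)=a^{2t+1}o_{k+1}(M)=0$, and Lemma~4(a) gives Theorem~3.

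\smallskip
{\bf Proof} of Lemma~7. We first recall the Singer construction; see [17], [20]. For an $A$-module $J$, let $\cS J$ be the sum of copies $e_c\otimes J$, $c\in\Z$, with $e_c$ of degree $c$ and
$$Sq^p(e_c\otimes h)=\sum\nolimits_i\binom{c-i}{p-2i}\,e_{c+p-i}\otimes Sq^ih.$$
Let $\cS_kJ$ be the submodule spanned by the $e_c\otimes h$ with $c-|h|\ge k$. For $J=H^*(Z)$, the module $\cS_kJ$ is the quotient of $H^*(NZ\br k)$ by the image of the transfer. The map $a^*$ kills transfers and induces the inclusions of these quotients. Hence for $S\ge\ell$ the map $H^*(NZ\br{-\ell})\to H^*(NZ\br{-S-1})$ factors through the inclusion $\cS_{-\ell}J\subset\cS_{-S}J$.

Let $A_r\subset A$ be generated by $Sq^1,\dots,Sq^{2^r}$, and let $\theta_r$ be its top degree. For $r\ge 1$ the formula above makes $\cS J$ an $A_r$-module for every $A_{r-1}$-module $J$. Moreover, $\cS A_{r-1}$ is $A_r$-free on the elements $e_c\otimes1$ with $c\equiv-1\pmod{2^{r+1}}$ [17, \S2]. For such $c$, sending $e_c\otimes h$ to $h$ and all other $e_{c'}\otimes h$ to zero defines a map $\Z_2\otimes_{A_r}\cS J\to\Sigma^c\,\Z_2\otimes_{A_{r-1}}J$. Indeed, $\binom{c-2^i}{2^i}$ is even for $i\le r$. Applying these maps to a free resolution of $J$, we get a natural isomorphism
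$$\Tor^{A_r}(\Z_2,\cS J)\cong\bigoplus_{c\equiv-1\ (2^{r+1})}\Sigma^c\,\Tor^{A_{r-1}}(\Z_2,J).\eqno(4)$$
By this description, increasing $r$ to $r'$ discards the summands with $c\not\equiv-1\pmod{2^{r'+1}}$ and acts by change of rings on the others.

\smallskip
{\it Claim. For each $\ell\ge1$ there are $S\ge\ell$ and a power of two $q$ such that, if $J$ vanishes below degree $b$ and $3(b+1)\equiv1\pmod q$, then the map
$$\Tor^A_{j,u}(\Z_2,\cS_{-\ell}J)\to\Tor^A_{j,u}(\Z_2,\cS_{-S}J)$$
is zero for $j\le\ell$ and $u\le2b+\ell$.}
\smallskip

Choose $r\ge1$ with $2^{r+1}>2\ell$, and put $w=2\ell+(\ell+1)\theta_{r-1}$. Choose $r'\ge r$ with $q=2^{r'+1}>3w+1$, and put $S=3\ell+(\ell+3)\theta_{r'}$.

Represent a class by a cycle $\zeta$ in the bar complex. The module $\cS_{-\ell}J$ vanishes below degree $2b-\ell$, so we may assume $u\ge2b-\ell$. The Steenrod operations in $\zeta$ have degree at most $2\ell$ and thus lie in $A_r$. The elements $h$ in $\zeta$ have degree at most $b+\ell$. Let $J'\subset J''$ be the submodules of $J$ generated over $A_{r-1}$ and over $A_{r'-1}$ by the elements of degree at most $b+\ell$. Then $\zeta$ defines a class in $\Tor_{j,u}^{A_r}(\Z_2,\cS J')$.

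The group $\Tor_j^{A_{r-1}}(\Z_2,J')$ lies in degrees from $b$ to $b+\ell+(j+1)\theta_{r-1}$. So in (4) the class has nonzero components only for $|c-b|\le w$. If $c\equiv-1\pmod q$, then $3(b-c)-1$ is a nonzero multiple of $q$, and so $|c-b|>w$. Hence $\zeta$ bounds in the bar complex of $\cS J''$ over $A_{r'}$. Every $e_c\otimes h$ occurring in a bounding chain satisfies
$$c-|h|\ge u-(j+1)\theta_{r'}-2|h|\ge2b-\ell-(\ell+1)\theta_{r'}-2(b+\ell+\theta_{r'})=-S.$$
So this chain has coefficients in $\cS_{-S}J$. The Claim is proved.

Put $f=\lfloor d/2\rfloor+4$, $\ell_0=d+f$ and $\ell_{i+1}=S(\ell_i)+1$. Let $s=\ell_f$, and let $q$ be the largest of the numbers $q(\ell_i)$, $i<f$. By the Claim, each map $NZ\br{-\ell_{i+1}}\to NZ\br{-\ell_i}$ is zero on the Adams $E_2$-term in stem $2b+d$ and filtration at most $f$. So it sends a class of filtration $\ge j$ in $\pi_{2b+d}$, where $j\le f$, to a class of filtration $\ge j+1$. Therefore the image of $\pi_{2b+d}(NZ\br{-s})$ in $\pi_{2b+d}(NZ\br{-1})$ has filtration at least $f$. Now apply Lemma~6 to the $(2b-1)$-connective spectrum $S^{-\sigma}\wedge NZ$, with $e=d+1$. $\square$

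\bigskip

\noindent[1] H. Whitney, Ann. Math. 45 (1944), p. 220--246.

\noindent[2] W. S. Massey, Amer. J. Math. 82 (1960), p. 92--102.

\noindent[3] E. H. Brown and F. P. Peterson, Comment. Math. Helv. 54 (1979), p. 405--430.

\noindent[4] R. L. Cohen, Ann. Math. 122 (1985), p. 237--328.

\noindent[5] S. Gitler, Proc. Sympos. Pure Math. 22 (1971), p. 87--96.

\noindent[6] A. Skopenkov, Embedding and knotting of manifolds in Euclidean spaces, arXiv:math/0604045.

\noindent[7] R. L. W. Brown, Canad. J. Math. 23 (1971), p. 1102--1115.

\noindent[8] A. Haefliger and M. W. Hirsch, Topology 2 (1963), p. 129--135.

\noindent[9] D. R. Bausum, Trans. Amer. Math. Soc. 213 (1975), p. 263--303.

\noindent[10] M. Cencelj, D. Repov\v s and M. Skopenkov, Homotopy type of the complement of an immersion and classification of embeddings of tori, arXiv:0803.4285.

\noindent[11] A. Haefliger, Comment. Math. Helv. 37 (1962--63), p. 155--176.

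\noindent[12] M. C. Crabb, $\Z/2$-homotopy theory, London Math. Soc. Lecture Note Ser. 44, 1980.

\noindent[13] A. K. Bousfield and D. M. Kan, Homotopy limits, completions and localizations, Lecture Notes in Math. 304, 1972.

\noindent[14] T. Pirashvili, Trudy Tbiliss. Mat. Inst. Razmadze 91 (1988), p. 44--54.

\noindent[15] V. Franjou, J. Lannes and L. Schwartz, Invent. Math. 115 (1994), p. 513--538.

\noindent[16] W. H. Lin, D. M. Davis, M. E. Mahowald and J. F. Adams, Math. Proc. Cambridge Philos. Soc. 87 (1980), p. 459--469.

\noindent[17] J. F. Adams, J. H. Gunawardena and H. Miller, Topology 24 (1985), p. 435--460.

\noindent[18] J. F. Adams, Proc. Cambridge Philos. Soc. 62 (1966), p. 365--377.

\noindent[19] J.-P. Serre, Comment. Math. Helv. 27 (1953), p. 198--232.

\noindent[20] S. Lun\o e-Nielsen and J. Rognes, Doc. Math. 17 (2012), p. 861--909.

\end{document}
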